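\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\renewcommand\P{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\eps{\varepsilon}
\newcommand\rr{\mathfrak r}
\newcommand\cC{\mathsf C}
\newcommand\cS{\mathcal S}
\newcommand\av[1]{\langle #1\rangle}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Nodal Count for the Planar Anderson Model]{Nodal Count and Random Waves for the Planar Anderson Model in Arbitrarily Large Volume}
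\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the eigenvectors of the Anderson model on the two-dimensional discrete torus. We prove that a typical eigenvector, seen from a uniformly random site and divided by its local amplitude, is close in law to Berry's Gaussian random wave. The error tends to zero with the disorder, uniformly in the volume. The theorem therefore applies in the thermodynamic limit at small fixed disorder, where eigenvectors are expected to be localized and almost every site lies in their exponentially small tails. It gives the leading order of the nodal count and of the number of nodal domains. The limiting distribution of the nodal count is explicit and is not Gaussian.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the nodal count sequence of the two-dimensional Anderson model, at small disorder and in arbitrarily large volume. Let $\Lambda=(\Z/L\Z)^2$, let $n=L^2$, and consider the $n\times n$ matrix
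\[H=A+\eps V,\qquad (Au)(x)=-\sum_{y\sim x}u(y).\]
The matrix $V$ is diagonal. Its entries are i.i.d., with mean zero, variance one and a bounded density, and are either bounded or Gaussian. Almost surely the eigenvalues $\lambda_1<\dots<\lambda_n$ are simple and the real unit eigenvectors $\psi_k$ vanish nowhere. The \emph{nodal count} $\phi(H,k)$ is the number of edges $xy$, out of $2n$, with $H_{xy}\psi_k(x)\psi_k(y)>0$. These are the edges on which $\psi_k$ changes sign.

Most predictions about nodal sets come from Berry's conjecture \cite{Berry}, which says that eigenfunctions of a chaotic system look locally like a Gaussian superposition of plane waves of one energy. Precise formulations, in which one observes a single eigenfunction from a random point, are given in \cite{Ing,ABL}. The conjecture underlies the nodal statistics proposed by Blum, Gnutzmann and Smilansky \cite{BGS} and by Bogomolny and Schmit \cite{BoS}. Much is known about the nodal sets of the Gaussian waves themselves \cite{NS}, and far less about actual eigenfunctions. Gaussian behavior has been proved for certain arithmetic eigenfunctions of the flat torus \cite{Bou}, and for Lagrangian states propagated under a small random potential \cite{IV}.

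On a connected graph with first Betti number $\beta$, the nodal surplus $\phi(H,k)-(k-1)$ lies between $0$ and $\beta$ \cite{Berk}. Alon and Goresky conjectured that for randomly signed matrices its distribution becomes Gaussian as $\beta\to\infty$ \cite{AG}. Alon, Mikulincer and Urschel \cite{AMU}, whose work is our starting point, disproved this. They showed that in an orthogonally invariant ensemble the nodal count is, to leading order, a function of the eigenvalue. In those ensembles the eigenvectors are Haar distributed by definition. For random regular graphs, the Gaussian wave model is due to Elon \cite{Elon}. Backhausz and Szegedy \cite{BSz} proved it with a possibly vanishing variance, and He, Huang and Wang \cite{HHW} obtained variance one in the bulk.

The planar Anderson model poses a different problem. It is expected to be localized for every $\eps>0$ \cite{AALR}, and a proof of pure point spectrum for uniform potentials has been announced \cite{OAI}. At weak disorder there are lower bounds on the localization length, due to Schlag, Shubin and Wolff \cite{SSW} and to Black, Drogin and Hern\'andez \cite{BDH}. When $L\to\infty$ with $\eps$ fixed, however, almost every edge should lie where $\psi_k$ is exponentially small. No $\ell^2$ approximation of $\psi_k$ then says anything about $\phi(H,k)$. We show that Berry's model describes these tails as well.

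Let $e(\xi)=-2\cos\xi_1-2\cos\xi_2$ be the symbol of $A$. Let $\nu$ be the density of $e(\xi)$ when $\xi$ is uniform on $(\R/2\pi\Z)^2$. For $0<|E|<4$, let $\mu_E$ be the law of $\xi$ conditioned on $e(\xi)=E$.

\begin{definition}
The \emph{random wave} $\Psi_E$ is the centered real Gaussian field on $\Z^2$ with covariance $\E\Psi_E(x)\Psi_E(x+y)=J_E(y):=\int e^{i\xi\cdot y}\,d\mu_E(\xi)$. For other values of $E$ we set $\Psi_E=0$.

Fix a radial probability density $\kappa$ on $\R^2$, supported in the unit disk, with $\sqrt\kappa$ smooth, and put $\kappa_t(x)=t^{-2}\kappa(x/t)$. Let $R=\eps^{-2}$, which is the order of the mean free path. The \emph{local amplitude} of a vector $u$ is
\[\sigma_u(x)=\Big(\sum_{y\in\Z^2}\kappa_R(y)\,|u(x+y)|^2\Big)^{1/2}.\]
\end{definition}

Given a finite set $B\subset\Z^2$ and a bounded continuous $g:\R^B\to\R$, write
\begin{equation}\label{eq:h}
h_{u,E}(x)=g\Big(\Big(\frac{u(x+y)}{\sigma_u(x)}\Big)_{y\in B}\Big)-\E\, g\big(\Psi_E|_B\big),
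\end{equation}
with $h_{u,E}(x)=0$ if $\sigma_u(x)=0$.

\begin{theorem}\label{thm:main}
For every $B$ and $g$,
\begin{equation}\label{eq:main}
\lim_{\eps\to0}\ \sup_{L\ge\eps^{-3}}\ \E\,\frac1n\sum_{k=1}^n\Big|\frac1n\sum_{x\in\Lambda}h_{\psi_k,\lambda_k}(x)\Big|=0.
\end{equation}
The same holds if each site $x$ is given the weight $\sigma_{\psi_k}(x)^2$ in place of $1/n$.
\end{theorem}

There is no upper bound on $L$. The weighted statement describes an eigenvector where its mass is, and \eqref{eq:main} describes it at a typical site. To our knowledge neither was known at fixed disorder in large volume. Nodal statistics require \eqref{eq:main}.

Let $\mathcal D(H,k)$ be the number of nodal domains of $\psi_k$, that is, of maximal connected sets on which it has constant sign. Let $c(E)=\E\,|\mathcal C_0|^{-1}$, where $\mathcal C_0$ is the nodal domain of $\Psi_E$ that contains the origin.

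\begin{corollary}[Nodal statistics]\label{cor:nodal}
For every $\tau>0$ there is $\eps_0>0$ such that, for $\eps<\eps_0$ and all $L\ge\eps^{-3}$, the following holds with probability at least $1-\tau$. All but $\tau n$ indices $k$ satisfy $0<|\lambda_k|<4$ and
\[\Big|\frac{\phi(H,k)}{2n}-\frac1\pi\arccos\Big(-\frac{\lambda_k}4\Big)\Big|\le\tau,\qquad\Big|\frac{\mathcal D(H,k)}n-c(\lambda_k)\Big|\le\tau.\]
Here $c(E)>0$ for $0<|E|<4$. Consequently, as $\eps\to0$, the empirical distribution of $(\phi(H,k)/2n)_{k\le n}$ converges in probability, uniformly in $L\ge\eps^{-3}$, to the law of
\[\frac1\pi\arccos\frac{\cos\xi_1+\cos\xi_2}2,\qquad \xi\text{ uniform on }(\R/2\pi\Z)^2.\]
\end{corollary}

As in \cite{AMU}, the nodal count follows the eigenvalue, although the dependence is now nonlinear. Since $\beta=n+1$, the surplus divided by $\beta$ has the limiting law of $\frac2\pi\arccos(-E/4)-\int_{-4}^E\nu$ with $E\sim\nu$. This law is bounded and nondegenerate, so it is not Gaussian.

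The proof has three parts. First, we replace the entries of $V$ by free semicircular variables, which the results of \cite{BBH,BCSH,BH} allow in quadratic inequalities. In the free model an approximate eigenvector splits into an outgoing and an incoming wave. This gives transport estimates for all approximate eigenvectors at once. It also shows that they are nearly orthogonal to any prescribed family of $e^{\eta R}$ vectors, for small $\eta$.

Second, we show that the error in Stein's identity for such a vector is its inner product with a member of a prescribed family of this size. This gives Gaussian statistics wherever the vector has mass. That entropy can force Gaussianity is the idea of \cite{BSz}, and the role of the small family recalls Eldan's low-complexity gradients \cite{Eld}. Our counting argument is different from both.

Third, we pass to the tails. Resampling single sites shows that $\log|\psi_k|$ takes nearby values at two points whenever a Green's function between them is not too small. Every point turns out to be linked in this way to a set of positive density. This yields a Harnack inequality with a polynomial constant, and a martingale argument across scales removes the polynomial loss.

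\subsection*{\bf Further questions:}
Our results are of leading order and give no rate in $\eps$. It would be interesting to know the fluctuations of $\phi(H,k)$ at fixed $\eps$, in analogy with the central limit conjecture of \cite{AMU}. Dimension two enters through Lemma \ref{lem:geom}(a), and we do not know how to replace it in higher dimensions. The density of $V_x$ is used only in Lemma \ref{lem:harnack}. Thus the weighted part of Theorem \ref{thm:main} also holds for Bernoulli potentials, for which we leave \eqref{eq:main} open.

\section{Preliminaries and Proof of the Corollary}
\subsection{Asymptotic notation and conventions}
Fix a compact set $I\subset(-4,4)\setminus\{0\}$ and put $\ell=\log(1/\eps)$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $I,\kappa,B,g$ and the law of $V_x$. The notation $o(1)$ refers to $\eps\to0$ with the other parameters fixed, uniformly in $E\in I$ and in $L$, and $\eps$ is always small in terms of the fixed parameters. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $\exp(-\eps^{-c})$, for an absolute $c>0$.

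We write $\av b=n^{-1}\operatorname{Tr}b$ for a matrix $b$, and $(U_yu)(x)=u(x+y)$. For a square $Q$, we write $tQ$ for its concentric dilate and $\|u\|_Q$ for the $\ell^2(Q)$ norm. For $E\in I$ set
\[\mathfrak m=\int\frac{\nu(t)\,dt}{t-E-i0},\qquad\gamma=\pi\nu(E)\eps^2,\qquad E_*=E+\eps^2\Re\mathfrak m,\qquad\zeta_\pm=E_*\pm i\gamma.\]
A vector $u$ is a \emph{$\delta$-quasimode} if $\|(H-E)u\|\le\delta\gamma\|u\|$.

Until Proposition \ref{prop:gauss}, unless stated otherwise, $E\in I$ is fixed and the torus is an auxiliary one with $\eps^{-2}\le L\le\eps^{-3}$. A function supported in the interior of a square of a larger torus can be \emph{transplanted} to an auxiliary torus, by identifying opposite sides of the square and keeping the potential.

\subsection{Preliminaries on the Fermi curve}
The curve $F_E=\{e=E\}$ is analytic, closed, and symmetric under $\xi\mapsto-\xi$. Its curvature is a nonzero multiple of $E(1-\cos\xi_1\cos\xi_2)$, so it bounds a strictly convex disk. The classical lattice point estimate for such domains, proved by Poisson summation (see \cite{Hl}), reads
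\begin{equation}\label{eq:count}
\frac1n\sum_{e(\xi)\le t}f(\xi)=\int_{e\le t}f\,\frac{d\xi}{(2\pi)^2}+O\big(L^{-4/3}\|f\|_{C^3}\big)
\end{equation}
for $t$ near $I$. Here and below, sums and counts over frequencies refer to the dual group of $\Lambda$. Note that $L^{-4/3}\lesssim\gamma\eps^{2/3}$. For $f=1$ and arbitrary $t$ the error is $O(1/L)$.

For a large constant $K$, let $\cS=\{\xi:|e(\xi)-E_*|\le K\gamma\}$, and let $P=P_K$ be the Fourier projection onto $\cS$. By \eqref{eq:count}, $|\cS|\asymp K\eps^2n$, and the uniform measure on $\cS$ is weakly asymptotic to $\mu_E$. Let $\mathcal N_\theta$ be the $\theta$-neighborhood of $\{0\}\cup2F_E$. Intersection estimates of the following kind were used in \cite{SSW}.

\begin{lemma}\label{lem:geom}
Let $\eps^{1/4}\le\theta\le c$ and $\Delta\ge\eps^2$, where $c>0$ is a small constant.
\begin{enumerate}[(a)]
\item If $q\notin\mathcal N_\theta$ and $\Delta\le c\theta$, then $O(\theta^{-4}\Delta^2n)$ frequencies $\xi$ satisfy both $|e(\xi)-E|\le\Delta$ and $|e(\xi+q)-E|\le\Delta$.
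\item Each translate of $\mathcal N_\theta$ contains $O(\theta^{1/4}\Delta n)$ frequencies with $|e(\xi)-E|\le\Delta$.
\item Put $\Gamma(q)=|\cS\cap(\cS-q)|/|\cS|$. For every $\tau>0$ there is $p=p(K,\tau)$ such that $\Gamma(q)\le\tau$ for $|q|\ge p\eps^2$. For independent uniform $\xi,\xi'\in\cS$ we have $\sup_q\P(q+\xi+\xi'\in\cS)=o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For such $\xi$, the point $\xi+q$ is at distance at least $\theta/2$ from $\pm\xi$. By curvature, $|\det(\nabla e(\xi),\nabla e(\xi+q))|\gtrsim\theta$. So on a disk of radius $c'\theta$ around $\xi$, the map $(e(\cdot),e(\cdot+q))$ contracts distances by a factor at most $O(1/\theta)$. The set is therefore covered by $O(\theta^{-2})$ disks of radius $O(\Delta/\theta)$, and $L\Delta\ge1$.

(b) If $\Delta\ge\sqrt\theta$, use that $\mathcal N_\theta$ has area $O(\theta)$. Otherwise, note that at any tangency between $F_E$ and a translate of $2F_E$ the curvatures differ by a factor of two. By compactness, the points within $O(\sqrt\theta)$ of both curves lie in $O(1)$ disks of radius $O(\theta^{1/4})$. Apply \eqref{eq:count} to a bump function on each disk.

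(c) Suppose $|q|/\eps^2\to\infty$ along a sequence with $E\to E_0$. The function $(e(\cdot+q)-e)/|q|$ is $o(1)$ on $\cS\cap(\cS-q)$. Along a subsequence it converges uniformly, either to a directional derivative of $e$ or to a multiple of $e(\cdot+q_0)-e$ with $q_0\ne0$. The limit is analytic. It does not vanish identically on $F_{E_0}$, since that curve is neither straight nor invariant under a translation. Its zero set is thus $\mu_{E_0}$-null, and $\Gamma(q)\to0$. The last claim follows because the probability equals $\E\Gamma(q+\xi)$ and $\mu_E$ has no atoms.
\end{proof}

We also allow $K=\infty$, with $P_\infty=1$. Define
\[M_\pm=P(A-\zeta_\pm)^{-1},\qquad\rho=\eps^2\av{|M_+|^2},\qquad z_\pm=\zeta_\pm-\eps^2\av{M_\pm}.\]
Put $E_\infty=E$ and $E_K=E_*$ for finite $K$, and define the weights
\[Y=Y_\infty=\Big(1+\frac{|A-E|}{\ell^2\eps^2}\Big)^{-1/2},\qquad Y_K=\Big(1+\frac{|A-E_*|}\gamma\Big)^{-1/4}.\]
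Summation by parts in \eqref{eq:count} gives $\av{M_+}=\mathfrak m+O(\eps^{2/3})$ for $K=\infty$, and $\av{M_+}=i\pi\nu(E)+O(1/K)$ for finite $K$. In the same way, with $\iota=1/K+\eps^{2/3}$,
\begin{gather}
|\rho-1|+\eps^2|\av{M_\pm^2}|+\gamma^{-1}|z_\pm-E_K|\lesssim\iota,\label{eq:iota}\\
\eps^2\av{|M_\pm|^2Y_K^{-2}}\lesssim1,\qquad\av{Y^2}\lesssim\ell^3\eps^2.\label{eq:weights}
\end{gather}

Now take $K=\infty$. For signs $\alpha,\alpha'$ and fixed $y\in\Z^2$, let
\[S_y^{\alpha\alpha'}(x)=\eps^2\,\overline{M_\alpha(x,0)}\,M_{\alpha'}(x+y,0),\qquad S=S_0^{++}=S_0^{--}.\]
The kernel $S$ is the random walk step that governs diffusion in \cite{BDH}. It has mass $\rho$ and the symmetries of the lattice. Define measures on $\R^2$ by
\[\Sigma_y^\pm=\int\!\!\int_0^\infty e^{i\xi\cdot y}\,\delta_{\pm t\nabla e(\xi)}\,2e^{-2t}\,dt\,d\mu_E(\xi),\qquad\Sigma=\Sigma_0^\pm.\]
Let $\mathcal L_m$ be the set of real functions on $\R^2/L\Z^2$ that are bounded by $1$ and are $m/R$-Lipschitz.

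\begin{lemma}\label{lem:kernel}
We have $\sum_xS(x)e^{c|x|/R}\lesssim1$ for some $c>0$. For fixed $m$, uniformly in $s\in\mathcal L_m$,
\[\sum_xS_y^{\alpha\alpha'}(x)s(x)=\mathbf 1_{\alpha=\alpha'}\int s(X/\gamma)\,d\Sigma_y^\alpha(X)+o(1).\]
Moreover, $\|\Sigma^{*j}(\cdot-X)-\Sigma^{*j}\|_{\rm TV}\to0$ as $j\to\infty$, uniformly for bounded $X$ and $E\in I$.
\end{lemma}
\begin{proof}
The first claim is the Combes--Thomas bound. If $\varphi=M_+\delta_0$ and $f=e^{c|x|/R}$, then $f\varphi=\varphi+M_+[A,f]\varphi$, and the last term has norm $O(c)\|f\varphi\|$.

By this tightness, it suffices to check the second claim for characters $s=e^{iq\cdot x}$ with $|q|=O(\gamma)$. Use Plancherel, \eqref{eq:count}, and the variable $t=(e(\xi)-E_*)/\gamma$. For $\alpha=\alpha'=+$, and with $w=q\cdot\nabla e(\xi)/\gamma$, the sum equals
\[\int e^{i\xi\cdot y}\int\frac{dt}{\pi(t+w+i)(t-i)}\,d\mu_E+o(1)=\int e^{i\xi\cdot y}\frac2{2-iw}\,d\mu_E+o(1),\]
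as required. The case $\alpha=\alpha'=-$ is symmetric. For $\alpha\ne\alpha'$ both poles lie in one half-plane and the integral vanishes.

Finally, by curvature, $\Sigma$ dominates a fixed multiple of the uniform law on a small square. A sum of $j$ steps therefore contains, with probability tending to one, a growing number of uniform steps. This gives the last claim.
\end{proof}

\subsection{Preliminaries on the free model}
Let $c_x$, $x\in\Lambda$, be the creation operators on the full Fock space $\mathcal F$, with vacuum $\Omega$. Thus $c_x^*c_y=\mathbf 1_{x=y}$ and $c_x^*\Omega=0$. The \emph{free model} of $X=X_0+\sum_xV_xX_x$ is the operator $X_{\rm free}=X_0\otimes1+\sum_xX_x\otimes(c_x+c_x^*)$. In particular $\eps V$ becomes $\cC+\cC^*$, where
\begin{equation}\label{eq:C}
\cC=\eps\sum_x\delta_x\delta_x^*\otimes c_x,\qquad\cC^*b\,\cC=\eps^2\diag(b)\quad\text{for every matrix }b.
\end{equation}
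For Hermitian $d\times d$ coefficients, put
\[\mathsf s^2=\Big\|\sum_xX_x^2\Big\|,\qquad\mathsf v=\sup_{\|t\|_2=1}\Big\|\sum_xt_xX_x\Big\|_{\rm HS}.\]
Then $\|X_{\rm free}-X_0\otimes1\|\le2\mathsf s$. We use the following known result.

\begin{proposition}[\cite{BBH,BCSH,BH}]\label{prop:free}
For $t\ge\log d$, with probability at least $1-2de^{-t}$, the Hausdorff distance between $\spec X$ and $\spec X_{\rm free}$ is $O\big(t\min(\mathsf s,\mathsf v)^{1/3}\max(\mathsf s,\mathsf v)^{2/3}\big)$.
\end{proposition}

This is a weakened form of the cited bounds. Put $\mathsf u=\min(\mathsf s,\mathsf v)$. For Gaussian $V$ the distance is $O(\sqrt{\mathsf{sv}}(\log d)^{3/4}+\mathsf u\sqrt t)$. One inclusion is \cite[Theorem 2.1]{BBH}, and the two-sided bound is in \cite{BCSH}. For bounded $V$, the spectrum universality theorem of \cite{BH} adds $O(\mathsf u^{1/3}\mathsf s^{2/3}t^{2/3}+\mathsf ut)$, because $\|X_x\|\le\mathsf u$.

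Let $W=\eps YVY/\gamma$. Write $V=V'+V''$, where $V''$ is the part of the function $x\mapsto V_x$ with frequencies in $\mathcal N_\theta$, and split $W=W'+W''$ accordingly. In the Fourier basis, the part of $W$ with frequencies in a symmetric set $\mathcal Q$ has
\begin{equation}\label{eq:sv}
\mathsf s^2=\frac{\eps^2}{\gamma^2n}\max_\xi\sum_{q\in\mathcal Q}Y(\xi)^2Y(\xi+q)^2,\qquad\mathsf v^2=\frac{\eps^2}{\gamma^2n}\max_{q\in\mathcal Q}\sum_\xi Y(\xi)^2Y(\xi+q)^2.
\end{equation}
The same formulas hold with $P$ in place of $Y$.

\begin{lemma}[Transfer]\label{lem:transfer}
There is an absolute $c_0\in(0,1)$ with the following property. Let $\mathfrak p=b+\sum_{i=1}^4\pm Z_i^*Z_i$ and $Z_i=B_i+B_i'WB_i''$, where $b=b^*$, $B_i$, $B_i'$, $B_i''$ are deterministic matrices of norm at most $\eps^{-c_0}$. Then, with probability at least $1-\exp(-\eps^{-c_0})$,
\[|\max\spec\mathfrak p-\max\spec\mathfrak p_{\rm free}|\le\eps^{c_0}.\]
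\end{lemma}
\begin{proof}
Take $\theta=\eps^{1/4}$. By \eqref{eq:weights}, both quantities in \eqref{eq:sv} are always $O(\ell^3)$. Lemma \ref{lem:geom}(b), summed over dyadic $\Delta$, gives $\mathsf s(W'')^2\lesssim\ell^3\eps^{1/16}$. We have $Y^2\le\ell^2\eps^{1/4}$ where $|e-E|>\eps^{7/4}$, so Lemma \ref{lem:geom}(a) with $\Delta=\eps^{7/4}$ gives $\mathsf v(W')^2\lesssim\ell^5\eps^{1/4}$. By Proposition \ref{prop:free}, $\|W''\|\le\eps^c$ and $\|W\|\le\ell^2$ w.h.p., and these bounds also hold in the free model.

We linearize as in \cite{HT}. Let $Z$ be the column of the $Z_i$, let $\mathsf J$ be the diagonal matrix of the signs, and set
\[X_t=\begin{pmatrix}b-t&Z^*\\Z&-\mathsf J\end{pmatrix}.\]
Its Schur complement is $\mathfrak p-t$. In both models, therefore, $t\in\spec\mathfrak p$ implies $0\in\spec X_t$, and
\[\dist(0,\spec X_t)\ge\eps^{5c_0}\min(1,\dist(t,\spec\mathfrak p)).\]
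Apply Proposition \ref{prop:free} to $X_t$ with $W'$ in place of $W$, for $t$ in an $\eps$-net of $[-1/\eps,1/\eps]$. If $c_0$ is small, the spectra of $X_t$ and its free model are within $\eps^{7c_0}$ of each other for all $|t|\le1/\eps$, with the required probability. The claim follows.
\end{proof}

From now on $a=c_0/100$.

\subsection{Proof of the corollary}
By the Hoffman--Wielandt inequality, the empirical eigenvalue distribution of $H$ converges to $\nu$ in probability as $\eps\to0$, uniformly in $L\ge\eps^{-3}$. So we may always discard the eigenvalues outside a large $I$.

\begin{proof}[Proof of Corollary \ref{cor:nodal}]
Each $\Psi_E(y)$ is standard Gaussian. Approximating from above and below, we see that \eqref{eq:main} also holds when $g$ is a function of the signs of its arguments. By symmetry, neighboring values of $\Psi_E$ have correlation $\int\cos\xi_1\,d\mu_E=-E/4$. By Sheppard's formula they have opposite signs with probability $\pi^{-1}\arccos(-E/4)$. This gives the claims about $\phi$.

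Next, $\mathcal D(H,k)=\sum_x|\mathcal C_x|^{-1}$, where $\mathcal C_x$ is the nodal domain of $x$. The summand is determined, up to an error $1/r$, by the signs within distance $r$ of $x$. This gives the claim about $\mathcal D$.

For positivity, choose $t\in(0,\pi)$ with $(t,t)\in F_E$. For generic $t'$, the function $\cos(tx_1+t')\cos(tx_2+t')$ has no zeros on $\Z^2$ and only finite nodal domains. Its frequencies lie on $F_E$, so its restriction to any finite set is in the support of the law of $\Psi_E$. Hence $\mathcal C_0$ is finite with positive probability.
\end{proof}

\section{Quasimodes and the Free Model}
Put $H_K=PHP$. For $u$ in the range of $P$, define the \emph{defect}
\[\rr_K(u)=\gamma^{-1}\|Y_K(H_K-E_K)u\|,\qquad\rr=\rr_\infty.\]
A $\delta$-quasimode has $\rr(u)\le\delta\|u\|$. We use the same notation in the free model, where $u\in\mathbb C^\Lambda\otimes\mathcal F$. There we define $T_\pm=-M_\pm\cC P$. By \eqref{eq:C} and \eqref{eq:weights},
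\begin{equation}\label{eq:T}
T_\pm^*T_\pm=\rho P,\qquad T_-^*T_+=\eps^2\av{M_+^2}P,\qquad\|Y_K^{-1}T_\pm\|\lesssim1.
\end{equation}
For $K=\infty$ and any function $s$,
\begin{equation}\label{eq:TsT}
T_\alpha^*sU_yT_{\alpha'}\text{ is multiplication by }x\mapsto\sum_zS_y^{\alpha\alpha'}(z)s(x+z).
\end{equation}

\begin{lemma}[Outgoing and incoming parts]\label{lem:split}
Let $K$ be large or infinite. In the free model, every $u$ in the range of $P$ can be written as $u=u_++u_-$, with
\begin{equation}\label{eq:split}
u_\pm=T_\pm^*(u_\pm+\mathsf g_\pm),\qquad\mathsf g_\pm=\pm\frac{(H_K-z_\mp)u}{2i\gamma\rho}.
\end{equation}
For $\sqrt\iota\le\tau\le1$ we have
\[\|u_\pm\|\lesssim\|u\|+\rr_K(u),\qquad\|u_\pm-T_\pm u_\pm\|\lesssim\tau\|u\|+\tau^{-1}\rr_K(u).\]
\end{lemma}
\begin{proof}
Put $\mathsf h_\pm=P\cC^*u+\eps^2\av{M_\pm}u$ and $f_\pm=(H_K-z_\pm)u$. Then $f_\pm=(A-\zeta_\pm)u+P\cC u+\mathsf h_\pm$. Applying $M_\pm$ gives
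\begin{equation}\label{eq:LS}
u=T_\pm u+M_\pm(f_\pm-\mathsf h_\pm).
\end{equation}
Now apply $P\cC^*$. Since $P\cC^*T_\pm=-\eps^2\av{M_\pm}P$ and $P\cC^*M_\pm=-T_\mp^*$, we get $\mathsf h_\pm=T_\mp^*(\mathsf h_\pm-f_\pm)$. Also $\mathsf h_+-\mathsf h_-=2i\gamma\rho u$. So the vectors $u_\pm=\mp\mathsf h_\mp/(2i\gamma\rho)$ sum to $u$ and satisfy \eqref{eq:split}.

Let $N=\max\|u_\pm\|$ and $d=\max\|u_\pm-T_\pm u_\pm\|$. Pairing \eqref{eq:split} with $u_\pm$ shows that
\[\|u_\pm-T_\pm u_\pm\|^2=(\rho-1)\|u_\pm\|^2+2\Re\langle T_\pm u_\pm,\mathsf g_\pm\rangle.\]
By \eqref{eq:iota} and \eqref{eq:T}, it follows that $d^2\lesssim\iota N^2+N(\rr_K(u)+\iota\|u\|)$. By \eqref{eq:T} again, $|\langle u_-,u_+\rangle|\lesssim\iota N^2+Nd$. Expanding $\|u_++u_-\|^2$ then gives $N\lesssim\|u\|+d$. These bounds on $d$ and $N$ imply the lemma.
\end{proof}

\begin{lemma}[Reduction to the shell]\label{lem:shell}
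Fix a large finite $K$ and let $P^\perp=1-P_K$. In the free model, and w.h.p.\ for $H$, every $u$ satisfies
\begin{gather*}
\|Y^{-1}u\|\lesssim\|u\|+\rr(u),\qquad\|P^\perp u\|\lesssim K^{-1/2}(\|u\|+\rr(u)),\\
\rr_K(P_Ku)\lesssim\rr(u)+K^{-1/4}\|u\|.
\end{gather*}
\end{lemma}
\begin{proof}
Work first in the free model, with $\|u\|+\rr(u)=1$. Let $M_+$ and $T_+$ be the operators for $K=\infty$. By \eqref{eq:LS}, $u=T_+u+M_+f$ with $\|Yf\|\lesssim\gamma$. The first bound follows from $\|Y^{-2}M_+\|\lesssim1/\gamma$. The second follows from
\[\eps^2\av{P^\perp|M_+|^2Y^{-2}}\lesssim1/K,\qquad\|P^\perp M_+Y^{-1}\|\lesssim1/(K\gamma).\]
By \eqref{eq:C}, the first of these quantities equals $\|\cC^*P^\perp M_+Y^{-1}\|^2$. Hence
\[\cC^*P^\perp u=-\eps^2\av{P^\perp M_+}u+O(\gamma K^{-1/2})=-\eps^2(\Re\mathfrak m)u+O(\gamma K^{-1/2}).\]
We also have $\|Y_KP\cC\|^2=\eps^2\av{PY_K^2}\lesssim\gamma^2\sqrt K$. The third bound now follows from
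\[(H_K-E_*)Pu=P(H-E)u-P\cC P^\perp u-P\big(\cC^*P^\perp u+\eps^2(\Re\mathfrak m)u\big).\]

Substitute $u=Y\tilde u$. We have $\gamma^{-1}Y(H-E)Y=W+\gamma^{-1}Y^2(A-E)$, where the last term has norm $O(\ell^2)$, and $\|PY^{-1}\|\le2$. So each bound, once squared, reads $\mathfrak p_{\rm free}\le0$ for a form allowed in Lemma \ref{lem:transfer}. It holds for $H$ with an error $\eps^{c_0}\|\tilde u\|^2$, which the first bound absorbs.
\end{proof}

Below, to \emph{transfer} a quadratic inequality means to repeat this last step.

\begin{proposition}[Orthogonality]\label{prop:orth}
For every $\tau>0$ there are $\delta,\eta>0$ such that the following holds for any deterministic set $\mathcal X$ of at most $e^{\eta R}$ unit vectors. W.h.p., every $\delta$-quasimode satisfies $|\langle\varphi,u\rangle|\le\tau\|u\|$ for all $\varphi\in\mathcal X$.
\end{proposition}
\begin{proof}
It suffices to obtain $O(\tau)$ for small $\tau$. Take $K=\tau^{-8}$ and $\delta=\tau^2$.

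\emph{Step 1: One vector.} In the free model with this $K$, let $S_K(x)=\eps^2|M_\pm(x,0)|^2$. Applying \eqref{eq:C} three times gives
\[(T_\pm^*)^3\varphi\varphi^*T_\pm^3=P\big(S_K*S_K*\eps^2|M_\pm^*\varphi|^2\big)P.\]
Here $\eps^2\|M_\pm^*\varphi\|^2\lesssim\eps^{-2}$ and $|\sum_xS_K(x)e^{iq\cdot x}|\lesssim K\Gamma(q)$. By Lemma \ref{lem:geom}(c),
\[\|S_K*S_K\|_\infty\lesssim\frac{K^2}n\sum_q\Gamma(q)^2=\frac{K^2|\cS|}n\,\E\,\Gamma(\xi-\xi')=o(\eps^2).\]
So $\|\varphi^*T_\pm^3\|=o(1)$, and Lemma \ref{lem:split} gives $\|\varphi^*u\|\lesssim\tau\|u\|+\tau^{-1}\rr_K(u)$ on the range of $P$. Let $Z=\tau^{-2}\gamma^{-1}Y_K(H_K-E_*)$, acting on that range. By Lemma \ref{lem:transfer}, w.h.p.
\[f_\varphi(V):=\sup_{u=Pu}\frac{|\langle\varphi,u\rangle|^2}{\|u\|^2+\|Zu\|^2}=\langle P\varphi,(1+Z^*Z)^{-1}P\varphi\rangle\lesssim\tau^2.\]

\emph{Step 2: Concentration.} Let $X=\left(\begin{smallmatrix}0&Z^*\\Z&0\end{smallmatrix}\right)$, $\mathsf G=(X-i)^{-1}$ and $\hat\varphi=P\varphi\oplus0$. Then $f_\varphi=\Im\langle\hat\varphi,\mathsf G\hat\varphi\rangle$, which is $1$-Lipschitz in $X$.

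Split $V=V'+V''$, now with a small constant $\theta$. We claim that w.h.p.
\[\|\eps PV''P\|/\gamma\lesssim(K\theta^{1/4})^{1/2}+o(1).\]
Indeed, frequencies in $\mathcal N_{\eps^{1/4}}$ contribute $o(1)$, as in Lemma \ref{lem:transfer}. The remaining part has $\mathsf v\le\eps^c$, so its norm is at most $2\mathsf s+o(1)$, and Lemma \ref{lem:geom}(b) bounds $\mathsf s$. Fix $\theta$ so that w.h.p.\ $|f_\varphi(V)-f_\varphi(V')|\le\tau^2$ for all $\varphi$. Then $\E f_\varphi(V')\lesssim\tau^2$.

Write $X(V')=X_0+\sum_xV_xX_x$. By \eqref{eq:sv} and Lemma \ref{lem:geom}(a), this matrix has $\mathsf v^2\le C_\tau/R$ and $\mathsf s\le C_\tau$. By the resolvent identity, changing $V_x$ by $t$ changes $f_\varphi(V')$ by at most
\[|t|\,|\langle\mathsf G^*\hat\varphi,X_x\mathsf G\hat\varphi\rangle|+t^2\|X_x\mathsf G^*\hat\varphi\|\,\|X_x\mathsf G\hat\varphi\|.\]
The squares of the two coefficients sum over $x$ to at most $\mathsf v^2$ and $\mathsf v^2\mathsf s^2$. Gaussian concentration, or \cite[Theorem 6.7]{BLM} for bounded $V$, gives $\eta=\eta(\tau)>0$ with
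\[\P\big(f_\varphi(V')>\E f_\varphi(V')+\tau^2\big)\le e^{-2\eta R}.\]
So w.h.p.\ $f_\varphi(V)\lesssim\tau^2$ for all $\varphi\in\mathcal X$. By Lemma \ref{lem:shell}, a unit $\delta$-quasimode has $\|ZPu\|\lesssim1$ and $\|P^\perp u\|\lesssim\tau$, which finishes the proof.
\end{proof}

In the rest of this section $K=\infty$.

\begin{proposition}[Local equilibrium]\label{prop:transport}
Fix $\tau>0$, $y\in\Z^2$ and $C_0\ge1$. There is $\delta>0$ such that for every fixed $m$, and $L\le\eps^{-2-5a}$, w.h.p.\ all $\delta$-quasimodes $u$ and all $s\in\mathcal L_m$ satisfy
\[|\langle u,s(U_y-J_E(y))u\rangle|+|\langle u,(s-\kappa_{C_0R}*s)u\rangle|\le\tau\|u\|^2.\]
\end{proposition}
\begin{proof}
Let $b$ be one of the two operators. Let $\varrho$ be, respectively, $\Sigma_y^\alpha-J_E(y)\Sigma$ or $\Sigma-\kappa_{C_0R\gamma}*\Sigma$. By \eqref{eq:TsT} and Lemma \ref{lem:kernel}, for fixed $j$,
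\[\|(T_\alpha^*)^{j+1}b\,T_{\alpha'}^{j+1}\|\le\mathbf 1_{\alpha=\alpha'}\|\varrho*\Sigma^{*j}\|_{\rm TV}+o(1).\]
The measure $\varrho$ has total mass zero and uniformly small tails. By the last part of Lemma \ref{lem:kernel}, we can make the right side as small as we wish with a $j$ that does not depend on $m$.

By Lemma \ref{lem:split}, $u$ differs from $\sum_\pm T_\pm^{j+1}u_\pm$ by $O(j\tau'\|u\|+j\rr(u)/\tau')$, for any fixed $\tau'>0$. Hence in the free model
\[|\langle u,bu\rangle|\le\tfrac\tau{10}\|u\|^2+C\rr(u)^2,\]
with $C$ independent of $m$. Transfer the real and imaginary parts for each $s$ in a net of $\mathcal L_m$ in the supremum norm. The net has $\exp(O_{m,\tau}(\eps^{-10a}))$ elements, so the union bound is allowed.
\end{proof}

The next estimate shows that a local solution has a nearly constant amplitude up to a small fraction of the size of its domain.

\begin{proposition}[Regularity at large scales]\label{prop:reg}
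Let $\eps^{-2-a}\le r\le\eps^{-2-4a}$, $L=8r$ and $\delta=R/r$. Let $Q$ be a square of side $r$. Let $\chi_1$ be a cutoff, smooth at scale $r$, equal to $1$ on $4Q$ and supported in $5Q$. Put
\[\mathcal E(v)=\|v\|+\delta^{-1}\rr(v)+\delta^{-2}\gamma^{-1}\|Y\chi_1(H-E)v\|.\]
Let $R\le t_0\le t_1\le r/4$. W.h.p., every $v$ satisfies
\[\big\|\kappa_{t_1}*|v|^2-\kappa_{t_0}*|v|^2\big\|_{\ell^1(Q)}\lesssim\Big(\frac{t_1}r+\frac R{t_0}+o(1)\Big)\mathcal E(v)^2.\]
\end{proposition}
\begin{proof}
By duality we must bound $\langle v,s'v\rangle$, where $s'=(\kappa_{t_1}-\kappa_{t_0})*s$ and $|s|\le\mathbf 1_Q$. These functions are bounded and $O(1/t_0)$-Lipschitz, so they have a $1/\ell$-net of size at most $\exp(\eps^{-9a})$. Since $Y(\xi+q)/Y(\xi)\le1+O(R|q|)$, expanding $\chi_1$ in a Fourier series gives $\|Y\chi_1Y^{-1}\|\lesssim1$. The inequality can therefore be transferred, and it suffices to prove it in the free model with $\mathcal E(v)=1$.

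\emph{Step 1: An energy identity.} Fix a sign, and write $T=T_\pm$, $w=v_\pm$ and $p=w-Tw$. Expanding $w=Tw+p$ gives, for any real function $b$,
\begin{equation}\label{eq:energy}
\langle w,(b-S*b)w\rangle=\langle p,bp\rangle+2\Re\langle bT^*p,w\rangle+2\Re\langle p,[b,T]w\rangle.
\end{equation}
If the entries $M_\pm(y,x)$ in the definition of $T$ are multiplied by $f(y,x)$, then by \eqref{eq:C} the resulting operator has squared norm $\max_x\sum_yS(y-x)|f(y,x)|^2$. With the tail bound on $S$, this gives
\[\|[b,T]\|\lesssim R\|\nabla b\|_\infty,\qquad\|[b,[b,T]]\|\lesssim R^2\|\nabla b\|_\infty^2.\]
It also shows that $T$ has norm $O(e^{-c/\delta})$ between sets at distance $\gtrsim r$.

Let $\chi$ be a cutoff, smooth at scale $r$, equal to $1$ on $2Q$ and supported in $3Q$. By \eqref{eq:split}, $T^*p=(1-\rho)w-T^*\mathsf g_\pm$. We have $\|Y\chi_1\mathsf g_\pm\|\lesssim\delta^2$ and $\|\mathsf g_\pm\|\lesssim1/\eps$. Splitting $\mathsf g_\pm$ with $\chi_1$ and $1-\chi_1$, we obtain $\|\chi T^*p\|\lesssim\delta^2$.

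\emph{Step 2: A Caccioppoli inequality.} Take $b=\chi^2$ in \eqref{eq:energy}. The left side is $O(\delta^2)$ because $S$ is even. Since $[\chi^2,T]=2\chi[\chi,T]-[\chi,[\chi,T]]$, we get $\|\chi p\|^2\lesssim\delta^2+\delta\|\chi p\|$. Thus $\|\chi p\|\lesssim\delta$.

\emph{Step 3: The test function.} Since $\kappa$ is radial, there is a smooth $k_0$, supported in the unit disk, with $\nabla k_0(x)=-x\kappa(x)$. It satisfies $\Delta[t^{-1}k_0(\cdot/t)]=\partial_t\kappa_t$. The smooth function
\[b(x)=\sum_ys(y)\int_{t_0}^{t_1}k_0\Big(\frac{x-y}t\Big)\frac{dt}t\]
is supported in $\frac32Q$, and
\[\Delta b=s',\qquad|b|\lesssim t_1^2,\qquad|\nabla b|\lesssim t_1,\qquad|\nabla^3b|\lesssim1/t_0.\]
By Steps 1 and 2, the right side of \eqref{eq:energy} is $O(\delta^2t_1^2+\delta Rt_1)=O(R^2t_1/r)$. By Taylor's formula and the symmetries of $S$,
\[S*b-b=d_0s'+O(R^3/t_0)+o(R^2),\qquad d_0=\tfrac14\sum_xS(x)|x|^2.\]
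Lemma \ref{lem:kernel} gives $d_0\asymp R^2$. This proves the desired bound for $\langle v_\pm,s'v_\pm\rangle$.

For the cross term, Lemma \ref{lem:split} with $\tau=\sqrt\delta$ gives
\[\langle v_-,s'v_+\rangle=\langle v_-,T_-^*s'T_+v_+\rangle+O(\sqrt\delta).\]
The kernel $S_0^{-+}$ has modulus $S$ and total mass $o(1)$. By \eqref{eq:TsT}, $\|T_-^*s'T_+\|\lesssim R/t_0+o(1)$.
\end{proof}

\begin{proposition}[Escape from a point source]\label{prop:escape}
On a torus of any side $L\ge\eps^{-3}$, let $Q'$ be a square of side between $R$ and $r'=\eps^{-2-3a}$, and let $x\in Q'$. W.h.p., every $u$ with $(H-E)u=\delta_x$ on $3Q'$ satisfies $\max_{3Q'\setminus Q'}|u|\ge\eps^{10}$.
\end{proposition}
\begin{proof}
Let $Q$ be the concentric square of side $r=\lfloor\eps^{-2-4a}\rfloor$. Work on the torus of Proposition \ref{prop:reg}, with $\delta=R/r$, and let $N=\lceil\delta^{-5}\rceil$.

\emph{Step 1: A test vector.} In the free model, the vectors $\omega_j^\pm=T_\pm^j(M_\pm\delta_x\otimes\Omega)$, $0\le j<N$, lie in different levels of $\mathcal F$, and $\|Y^{-1}\omega_j^\pm\|\lesssim1/\eps$. For $j\ge1$,
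\[(A-\zeta_\pm)\omega_j^\pm=-\cC\omega_{j-1}^\pm,\qquad\cC^*\omega_j^\pm=-\eps^2\av{M_\pm}\omega_{j-1}^\pm.\]
Hence $w_\pm=\sum_{j<N}(1-j/N)\omega_j^\pm$ satisfies
\[(H-z_\pm)w_\pm=\delta_x\otimes\Omega+\frac1N\big(\cC+\eps^2\av{M_\pm}\big)\sum_{j<N}\omega_j^\pm.\]
The sources cancel in $w=w_+-w_-$. The vacuum component of $w(x)$ is $2i\Im\av{M_+}$, so $\|w(x)\|\gtrsim1$. Using $\|Y\cC\|\lesssim\ell^2\gamma$ and \eqref{eq:iota}, we get
\[\|Y^{-1}w\|^2+N^2\ell^{-4}\rr(w)^2\lesssim N\eps^{-2}\|w(x)\|^2.\]
After increasing the constant, this says that a form allowed in Lemma \ref{lem:transfer} has $\max\spec\mathfrak p_{\rm free}\ge1$. So w.h.p.\ there is $w\in\mathbb C^\Lambda$ with
\[w(x)=1,\qquad\|w\|\lesssim\sqrt N/\eps,\qquad\rr(w)\lesssim\ell^2/(\eps\sqrt N).\]

\emph{Step 2: A confined solution would be a quasimode.} Suppose the conclusion fails, and transplant $v=\mathbf 1_{2Q'}u$. Then $(H-E)v=\delta_x+f$ with $\|f\|\le\eps^8$, so $\rr(v)\lesssim\ell^2/\eps$ by \eqref{eq:weights}. Pairing with $w$ and using Lemma \ref{lem:shell},
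\[1\le\gamma\,\rr(w)\|Y^{-1}v\|+\|w\|\|f\|\lesssim\frac{\eps\ell^2}{\sqrt N}\|v\|+o(1).\]
Thus $v\ne0$ and $\rr(v)\lesssim\ell^4N^{-1/2}\|v\|\le\delta^2\|v\|$. Since $\chi_1=1$ on the support of $(H-E)v$, it follows that $\mathcal E(v)\lesssim\|v\|$.

Apply Proposition \ref{prop:reg} with $t_0=r'$ and $t_1=\sqrt{rr'}$. The right side is $o(\|v\|^2)$. But a square of side $O(r')$ carries all the mass of $\kappa_{t_0}*|v|^2$ and only $o(\|v\|^2)$ of the mass of $\kappa_{t_1}*|v|^2$. This is a contradiction.
\end{proof}

\section{Gaussian Statistics of Quasimodes}
In this section $g\in C_c^\infty(\R^B)$. We begin with a deterministic lemma. It says that a nonlinear function of a wave, once its linear part is removed and it is projected back to the shell, takes few essentially different values.

\begin{lemma}[Few nonlinear remainders]\label{lem:entropy}
Fix $K,D,C_1<\infty$ and $\tau,\eta>0$, and let $L\le C_1R$. Consider real $w=Pw$ with $\|w\|^2\le Dn$, and $D/R$-Lipschitz functions $\varsigma$ with $1/D\le\varsigma\le D$. Put
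\[c=\kappa_{R/m}*e^{iw/\varsigma},\qquad\mathcal R(w,\varsigma)=P\big(\varsigma e^{iw/\varsigma}-icw\big).\]
If $m$ is a large enough constant, the set of all vectors $\mathcal R(w,\varsigma)$ is covered by $e^{\eta R}$ balls of radius $\tau\sqrt n$.
\end{lemma}
\begin{proof}
We show that $\mathcal R$ can be recovered from a very noisy observation of $w$. Constants may depend on $K,D,C_1$. Since $|\cS|\lesssim R$, we can fix $s$ with $D|\cS|/s^2\le\eta R/2$.

The pairs $(\varsigma,c)$ are covered by a number of balls of radius $1/m$ in the supremum norm that is bounded as $\eps\to0$. Fix one ball, with center $(\varsigma_0,c_0')$, and consider only those $(w,\varsigma)$ whose pair lies in it. Then $\mathcal R(w,\varsigma)$ is within $O(\sqrt n/m)$ of
\[\mathcal R_0(w)=P\big(\varsigma_0e^{iw/\varsigma_0}-ic_0'w\big).\]
Also $f_0=e^{iw/\varsigma_0}-c_0'$ is within $O(\sqrt n/m)$ of $e^{iw/\varsigma}-\kappa_{R/m}*e^{iw/\varsigma}$. So for fixed $p\ge1$ its unitary Fourier transform satisfies
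\begin{equation}\label{eq:low}
\sum_{|q|\le p\eps^2}|\hat f_0(q)|^2\lesssim p^2n/m^2.
\end{equation}

\emph{Step 1: An estimator.} Let $\Xi$ be the real centered Gaussian vector with covariance $nP/|\cS|$. Each $\Xi(x)$ has variance one. Define
\[\widetilde{\mathcal R}(w')=P\big(\varsigma_0e^{s^2/2\varsigma_0^2}e^{iw'/\varsigma_0}-ic_0'w'\big).\]
The generating function of the Hermite polynomials gives
\[\widetilde{\mathcal R}(w+s\Xi)-\mathcal R_0(w)=isP(f_0\Xi)+\sum_{j\ge2}\frac{(is)^j}{j!}P\big(\varsigma_0^{1-j}e^{iw/\varsigma_0}\mathrm{He}_j(\Xi)\big).\]
The terms are orthogonal in expectation. For any deterministic $f$, and independent uniform $\xi^{(1)},\xi^{(2)},\ldots\in\cS$,
\[\E\|P(f\,\mathrm{He}_j(\Xi))\|^2=j!\sum_q|\hat f(q)|^2\,\P\big(q+\xi^{(1)}+\dots+\xi^{(j)}\in\cS\big).\]
By Lemma \ref{lem:geom}(c), the terms with $j\ge2$ contribute $o(n)$ in total. The first term contributes $s^2\sum_q|\hat f_0(q)|^2\Gamma(q)$. Choose $p$ large by Lemma \ref{lem:geom}(c), and then $m$ large by \eqref{eq:low}. This makes the mean square error so small that the set
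\[\mathcal A_w=\{w':\|\widetilde{\mathcal R}(w')-\mathcal R_0(w)\|\le\tau\sqrt n/4\}\]
contains $w+s\Xi$ with probability at least $1/2$.

\emph{Step 2: Counting.} The density of the law of $w+s\Xi$ with respect to that of $s\Xi$ has second moment $\exp(\|w\|^2|\cS|/(ns^2))\le e^{\eta R/2}$. By Cauchy--Schwarz,
\[\P(s\Xi\in\mathcal A_w)\ge\tfrac14e^{-\eta R/2}.\]
Vectors $\mathcal R_0(w)$ at mutual distance greater than $\tau\sqrt n/2$ have disjoint sets $\mathcal A_w$, so there are at most $4e^{\eta R/2}$ of them. Take a maximal such family for each center $(\varsigma_0,c_0')$.
\end{proof}

Let $\Phi(t,Z)=t^2(g(Z/t)-\E g(\Psi_E|_B))$ for $t>0$ and $Z\in\R^B$, and $\Phi(0,Z)=0$. Then $\sigma_u(x)^2h_{u,E}(x)=\Phi(\sigma_u(x),u(x+\cdot)|_B)$. Since $g$ has compact support,
\begin{equation}\label{eq:Phi}
|\Phi(t,Z)-\Phi(t',Z')|\lesssim(t+t')(|t-t'|+|Z-Z'|).
\end{equation}

\begin{proposition}\label{prop:gauss}
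For every $\tau>0$ there is $\delta>0$ such that for every fixed $C_1$, and $L\le C_1R$, w.h.p.\ every real $\delta$-quasimode satisfies
\[\Big|\sum_x\sigma_u(x)^2h_{u,E}(x)\Big|\le\tau\|u\|^2.\]
\end{proposition}
\begin{proof}
Let $\|u\|=1$. Fix a large $\theta_*$ and then a small $\tau_1$. In this proof constants may depend on $\theta_*$, but not on $\tau_1$ or $C_1$. Take $K=\tau_1^{-2}$. Take $\delta,\eta$ from Propositions \ref{prop:orth} and \ref{prop:transport}, with tolerance $\tau_1$, $C_0=1$ and all $y\in B-B$. These choices do not involve $C_1$. Put
\[v=LPu,\qquad\varsigma=(n\sigma_u^2+\tau_1)^{1/2}.\]
Then $\|v-Lu\|\lesssim\tau_1\sqrt n$ by Lemma \ref{lem:shell}, and $\|\varsigma-L\sigma_u\|^2\le\tau_1n$.

Let $\varpi$ be the measure on $\R^B$ that gives mass $\varsigma(x)^2/n$ to $v(x+\cdot)|_B/\varsigma(x)$ for each $x$. Its Fourier transform is
\[\hat\varpi(\theta)=\frac1n\sum_x\varsigma^2e^{iw/\varsigma},\qquad w=\sum_{y\in B}\theta_yU_yv.\]
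For $|\theta|\le\theta_*$, the pair $(w,\varsigma)$ satisfies the hypotheses of Lemma \ref{lem:entropy} for some $D$. Apply that lemma with $\tau_1$, $\eta/2$ and a large $m\ge1/\tau_1$. Since $U_yv$ is in the range of $P$,
\[\partial_{\theta_y}\hat\varpi=\frac in\langle U_yv,\mathcal R(w,\varsigma)\rangle-\frac1n\sum_xc\,w\,U_yv.\]

We have $\|\mathcal R(w,\varsigma)\|\le\|\varsigma\|+2\|w\|\lesssim\sqrt n$. Apply Proposition \ref{prop:orth} to the normalized centers of the covering balls, shifted by $U_{-y}$ for $y\in B$. It shows that the first term is $O(\tau_1)$.

The function $c$ is bounded and $O(m/R)$-Lipschitz. By Proposition \ref{prop:transport},
\[\frac1n\sum_xc\,U_{y'}v\,U_yv=J_E(y-y')\sum_xc\,\sigma_u^2+O(\tau_1).\]
Moving the convolution from $c$ to $\sigma_u^2$, and using $\|\kappa_{R/m}*\sigma_u^2-\sigma_u^2\|_1\lesssim1/m$, we get $\sum_xc\,\sigma_u^2=\hat\varpi(\theta)+O(\tau_1)$. We have obtained Stein's equation
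\[\partial_{\theta_y}\hat\varpi(\theta)=-\sum_{y'\in B}J_E(y-y')\theta_{y'}\,\hat\varpi(\theta)+O(\tau_1),\qquad|\theta|\le\theta_*.\]
Also $\hat\varpi(0)=1+O(\tau_1)$. Integrating along rays shows that, on this ball, $\hat\varpi$ is within $O(\tau_1)$ of the characteristic function of $\Psi_E|_B$. As $\hat g$ is integrable, we can choose $\theta_*$ and then $\tau_1$ so that
\[\Big|\frac1n\sum_x\Phi\big(\varsigma(x),v(x+\cdot)|_B\big)\Big|\le\tau/2.\]
By \eqref{eq:Phi}, replacing $(\varsigma,v)$ by $(L\sigma_u,Lu)$ costs $O(\sqrt{\tau_1})$.
\end{proof}

Because $\delta$ does not depend on $C_1$, we can cut a solution on a large torus into quasimodes on small ones. From now on $L\ge\eps^{-3}$ is arbitrary.

\begin{corollary}\label{cor:glue}
For every $\tau>0$ there is a constant $C_2$ such that the following holds with $t=C_2R$. There are events $\mathcal G_z$, $z\in\Lambda$, each of high probability, such that
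\[\sum_{z\in Z}\big|\kappa_t*(\sigma_u^2h_{u,E})(z)\big|\le\tau\|u\|_{Z^+}^2\]
whenever $\mathcal G_z$ holds for all $z\in Z$, $E\in I$, and $u$ is a real solution of $(H-E)u=0$ on the $3t$-neighborhood $Z^+$ of $Z$.
\end{corollary}
\begin{proof}
Take $\delta$ from Proposition \ref{prop:gauss} for $\tau/3$. Let $\chi_z=\sqrt{\kappa_t(\cdot-z)}$, and transplant $u_z=\chi_zu$ to a torus of side $\lceil8t\rceil$. Let $\mathcal G_z$ be the event that the proposition holds on this torus for all energies in an $\eps^3$-net of $I$. We have
\[\sum_z\chi_z^2=1+o(1),\qquad\sum_z|\chi_z(x)-\chi_z(x')|^2\lesssim|x-x'|^2/t^2.\]
Hence $\sum_{z\in Z}\|(H-E)u_z\|^2\lesssim t^{-2}\|u\|_{Z^+}^2$. The $u_z$ that are not $\delta/2$-quasimodes therefore have total squared norm $O((\delta C_2)^{-2})\|u\|^2_{Z^+}$. The proposition applies to the others, at the nearest energy in the net. By the triangle inequality,
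\[\sum_{z\in Z}\sum_x\Big(|\sigma_{u_z}-\chi_z\sigma_u|^2+\sum_{y\in B}|U_yu_z-\chi_zU_yu|^2\Big)\lesssim C_2^{-2}\|u\|_{Z^+}^2.\]
Finally, the convolution in the statement equals $\sum_x\Phi(\chi_z(x)\sigma_u(x),\chi_z(x)u(x+\cdot)|_B)$. Use \eqref{eq:Phi} and take $C_2$ large.
\end{proof}

\section{Statistics of the Eigenvectors}
We deduce Theorem \ref{thm:main} from Corollary \ref{cor:glue} and two lemmas, which are proved in Subsection \ref{sec:lemmas}. Call a square $Q$ \emph{$D$-doubling} for $u$ if $0<\|u\|_{7Q}^2\le D\|u\|_Q^2$.

\begin{lemma}[One Gaussian subsquare]\label{lem:sub}
Fix $g\in C_c^\infty(\R^B)$, $D$ and $\tau>0$. There is an integer $m$ with the following property. Let $Q$ be a square whose side $r\in[\eps^{-2-a},\eps^{-2-3a}]$ is a multiple of $2^m$. W.h.p., for every $E\in I$ and every real solution of $(H-E)u=0$ on $7Q$ for which $Q$ is $D$-doubling, one of the $4^m$ dyadic subsquares $Q'$ of side $2^{-m}r$ satisfies
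\[\Big|\sum_{x\in Q'}h_{u,E}(x)\Big|\le\tau|Q'|,\qquad\Big|\Big\{x\in Q':\sigma_u(x)^2<\frac{\|u\|_Q^2}{40r^2}\Big\}\Big|\le\tau|Q'|.\]
\end{lemma}

Let $r_1$ be the least power of $2$ that exceeds $\eps^{-2-2a}$.

\begin{lemma}[Polynomial Harnack inequality]\label{lem:harnack}
There is a constant $C_*$ such that for every square $Q_0$ of side $9r_1$,
\[\E\,\Big|\Big\{k:\lambda_k\in I,\ \max_{Q_0}|\psi_k|>\eps^{-C_*}\min_{Q_0}|\psi_k|\Big\}\Big|\le\eps n.\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main} based on Lemmas \ref{lem:sub} and \ref{lem:harnack}]
We may restrict to $\lambda_k\in I$. The laws of $\Psi_E|_B$ are tight and the empirical measures have mass $1+o(1)$, so we may also assume $g\in C_c^\infty(\R^B)$.

For the weighted statement, apply Corollary \ref{cor:glue} to each $\psi_k$, with $Z$ the set of sites at which $\mathcal G_z$ holds. Since $\sum_k\psi_k(x)^2=1$, each $z\notin Z$ contributes $O(1)$ to the sum over $k$. The expected number of such $z$ is $o(n)$. This proves the weighted statement.

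For \eqref{eq:main}, average over translates of a square $Q_*$ of side $r_1$. W.h.p., Lemma \ref{lem:sub} holds for all dyadic subsquares of $Q_*$ of side at least $\eps^{-2-a}$. It therefore suffices to show the following, on this event. If an eigenvector $\psi$ with eigenvalue $\lambda\in I$ satisfies the Harnack inequality on $9Q_*$, then the average of $h=h_{\psi,\lambda}$ over $Q_*$ is $O(\tau)$.

Let $x$ be uniform in $Q_*$, and let $\P_x,\E_x$ refer to this choice. Let $Q_j(x)$ be the dyadic square of side $2^j$ that contains $x$, and let $h_j$ be the average of $h$ over it. Let $\mathcal J$ be the set of $j$ with $\eps^{-2-a}\le2^j\le r_1$, so that $|\mathcal J|\asymp\ell$.

Write $N_x(t)$ for the mass of $\psi^2$ on $x+[-t,t]^2$. By telescoping and the Harnack inequality,
\[\sum_{j\in\mathcal J}\log\frac{N_x(2^{j+2})}{N_x(\tau2^j)}\lesssim\ell\log(1/\tau).\]
So for a suitable $D=D(\tau)$ the ratio exceeds $D$ for at most $\tau|\mathcal J|$ values of $j$. The larger of these two squares contains $7Q_j(x)$. The smaller lies in $Q_j(x)$ with probability $1-O(\tau)$. Hence
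\begin{equation}\label{eq:doubling}
\sum_{j\in\mathcal J}\P_x\big(Q_j(x)\text{ is not $D$-doubling}\big)\lesssim\tau|\mathcal J|.
\end{equation}

Take $m$ from Lemma \ref{lem:sub}. If $Q_j(x)$ is $D$-doubling and $|h_j|>2\tau$, then the conditional expectation of $(h_j-h_{j-m})^2$ given $Q_j(x)$ is at least $4^{-m}\tau^2$. On the other hand, $(h_j)$ is a martingale as $j$ decreases, so $\sum_j\E_x(h_j-h_{j-m})^2\le m\|h\|_\infty^2$. Together with \eqref{eq:doubling}, this gives
\[\sum_{j\in\mathcal J}\P_x(|h_j|>2\tau)\lesssim\tau|\mathcal J|+m4^m\tau^{-2}.\]
Since $|\mathcal J|\to\infty$, some $j$ has $\E_x|h_j|\lesssim\tau$. The average of $h$ over $Q_*$ equals $\E_xh_j$, and the proof is complete.
\end{proof}

\subsection{Controlling the tails: proofs of Lemma \ref{lem:sub} and Lemma \ref{lem:harnack}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:sub}]
Normalize $\|u\|_Q=1$ and fix a small $\tau'$. Multiply $u$ by a smooth cutoff that equals $1$ on $6Q$ and is supported inside $7Q$. Transplant the product $v$ to the torus of side $8r$. Then $\|(H-E)v\|\lesssim\sqrt D/r$ and $\chi_1(H-E)v=0$. So $v$ is an $o(1)$-quasimode with $\mathcal E(v)\lesssim\sqrt D$. This remains true at the nearest energy in an $\eps^3$-net of $I$, over which we take a union bound.

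Apply Proposition \ref{prop:reg} with $t_0=C_0R$ and $t_1=r/C_0$, where $C_0$ is large in terms of $D/\tau'$. Proposition \ref{prop:transport} shows by duality that both $\kappa_R*v^2$ and $\kappa_{t_0}*v^2$ are within $o(1)$ of $\kappa_R*\kappa_{t_0}*v^2$ in $\ell^1$. Therefore
\[\|\sigma_u^2-\kappa_{t_1}*u^2\|_{\ell^1(Q)}\le\tau'.\]
On $Q$ the function $\kappa_{t_1}*u^2$ is $O(DC_0^3r^{-3})$-Lipschitz. So for large $m$ there are numbers $b_{Q'}\ge0$ with
\begin{equation}\label{eq:flat}
\sum_{Q'}\sum_{x\in Q'}|\sigma_u(x)^2-b_{Q'}|\le2\tau'.
\end{equation}

Now apply Corollary \ref{cor:glue} with tolerance $\tau'/D$, taking for $Z$ the points of $Q$ at distance more than $t$ from the boundaries of the subsquares. Since $t=o(r)$, the corollary and \eqref{eq:flat} give
\begin{equation}\label{eq:subh}
\sum_{Q'}b_{Q'}\Big|\sum_{x\in Q'}h_{u,E}(x)\Big|\lesssim\tau'.
\end{equation}
For $y\in Q$, at least $1/4-o(1)$ of the mass of $\kappa_R(\cdot-y)$ lies in $Q$. Hence $\sum_{Q'}b_{Q'}|Q'|\ge1/5$, and the squares with $b_{Q'}\ge1/(20r^2)$ contribute at least $1/10$ to this sum. For one of them, the corresponding terms of \eqref{eq:flat} and \eqref{eq:subh} are both $O(\tau')b_{Q'}|Q'|$. That square has the required properties if $\tau'$ is small.
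\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:harnack}]
Let $G=(H-E)^{-1}$ at a real energy $E\in I$, and let $\partial_x$ denote differentiation in the variable $\eps V_x$. Write $G(x,y)=p_{xy}/p$, where $p=\det(H-E)$ and $p_{xy}=\adj(H-E)_{xy}$. These polynomials are affine in each $V_z$. Recall that $p_{xy}$ is a sum, over self-avoiding paths from $x$ to $y$, of the determinant of $H-E$ on the complement of the path. By considering a shortest path we see that $p_{xy}\not\equiv0$.

\emph{Step 1: Reduction to a fixed energy.} The discriminant of $H$ is a nonzero polynomial in $V$, so the spectrum is almost surely simple. The column $(p_{xo})_x$ does not depend on $V_o$. At $E=\lambda_k$ it is a nonzero multiple of $\psi_k$ whenever $\psi_k(o)\ne0$. Spectral averaging \cite{SW} says that the measure $\sum_k\psi_k(o)^2\delta_{\lambda_k}$, integrated over $\eps V_o\in\R$, is Lebesgue measure. Insert $1=\sum_o\psi_k(o)^2$ and use the bound on the density of $V_o$. For any Borel set $\mathcal A$ of vectors that is invariant under nonzero scalings, we get
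\[\E\,|\{k:\lambda_k\in I,\ \psi_k\in\mathcal A\}|\lesssim\frac1\eps\sum_{o\in\Lambda}\int_I\P\big(G(\cdot,o)\in\mathcal A\big)\,dE.\]
(With $\R$ in place of $I$, this shows that eigenvectors almost surely vanish nowhere.) So fix $E$ and $o$, and put $F(x)=\ell^{-1}\log|G(x,o)|$. It suffices to show that $F$ has bounded oscillation on $Q_0$ with probability $1-O(\eps^3)$.

Let $Q_j=7^jQ_0$ for $0\le j\le j_*$, where $j_*$ is maximal such that $Q_{j_*}$ has side at most $\eps^{-2-3a}$. Then $j_*\asymp\ell$, and $\widehat Q=3Q_{j_*}$ has at most $\eps^{-5}$ sites.

\emph{Step 2: Single-site estimates.} We use single-site averaging in the manner of \cite{AM}. Let $t=\eps^{-20}$. If $f$ is affine in $V_x$, then $\P(|\partial_xf|>t|f|)\lesssim1/(\eps t)$. We apply this $O(\eps^{-10})$ times, so all the estimates below hold together with probability $1-O(\eps^9)$.

Since $\partial_xG(y,o)=-G(y,x)G(x,o)$, taking the logarithmic derivative of $p_{yo}/p$ gives
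\begin{equation}\label{eq:link}
|G(y,x)|\,|G(x,o)|\le2t\,|G(y,o)|,\qquad x,y\in\widehat Q.
\end{equation}
The same bound holds with $y$ in place of $o$. As $|G(y,y)|=|\partial_yp/p|\le t$, it follows that
\begin{equation}\label{eq:upper}
|G(x,y)|\le2t,\qquad x,y\in\widehat Q.
\end{equation}

Let $x\sim y$ be neighbors in $Q_0$, and let $y_1,y_2,y_3$ be the other neighbors of $y$. Differentiating in a site deletes it from the graph. Once $y_1,y_2,y_3$ are deleted, the only path from $x$ to $y$ is the edge. So $\partial_{y_1}\partial_{y_2}\partial_{y_3}p_{xy}=p'$, the determinant of $H-E$ with these five sites removed, and $|G(x,y)|\ge t^{-3}|p'/p|$. The ratio $p/p'$ is the determinant of a $5\times5$ Schur complement. Its entries are $O(t)$, by the proof of \eqref{eq:upper} applied to the smaller graph and the tail bound on $V$. Therefore
\begin{equation}\label{eq:neighbor}
|G(x,y)|\gtrsim t^{-8},\qquad x\sim y\text{ in }Q_0.
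\end{equation}

Call $x,y\in\widehat Q$ \emph{linked} if $|G(x,y)|\ge\eps^{200}$. Neighbors in $Q_0$ are linked by \eqref{eq:neighbor}. By \eqref{eq:link} and the symmetry of $G$, linked points satisfy $|F(x)-F(y)|\le250$.

\emph{Step 3: Every level set is large.} Let $\varpi$ be the average of the uniform probability measures on $Q_0,\dots,Q_{j_*-1}$. We claim that there is a constant $c_1>0$ such that, on the event of Step 2 and a further event of high probability,
\begin{equation}\label{eq:level}
\varpi\{z:|F(z)-F(x)|\le500\}\ge c_1\qquad\text{for every }x\in Q_0.
\end{equation}
Proposition \ref{prop:escape}, applied to $G(\cdot,x)$, gives $y\in\widehat Q\setminus Q_{j_*}$ with $|G(x,y)|\ge\eps^{10}$. The function $u=G(\cdot,y)$ solves $(H-E)u=0$ throughout $Q_{j_*}$, and by \eqref{eq:upper}
\[\eps^{10}\le\|u\|_{Q_0}\le\|u\|_{Q_{j_*}}\le\eps^{-23}.\]
Since $j_*\asymp\ell$, at least half of the squares $Q_j$, $j<j_*$, are $D$-doubling for $u$, with $D$ a constant.

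Apply Lemma \ref{lem:sub} to these squares, with $B=\{0\}$ and $\tau=1/10$. Take a function $0\le g\le1$ that vanishes on $[-1/10,1/10]$ and has Gaussian mean at least $3/4$. Each such $Q_j$ then contains at least $\frac124^{-m}|Q_j|$ points $z$ with $|u(z)|\ge\eps^{13}$. Each of these points is linked to $y$, and $y$ is linked to $x$. This proves \eqref{eq:level} with $c_1=4^{-m-1}$.

\emph{Step 4: Conclusion.} By \eqref{eq:level}, at most $1/c_1$ points of $Q_0$ can have values of $F$ that differ pairwise by more than $1000$. The square $Q_0$ is connected, and $F$ changes by at most $250$ along each of its edges. So the oscillation of $F$ on $Q_0$ is at most $C_*=1250/c_1$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ABL} M. Abert, N. Bergeron and E. Le Masson, \emph{Eigenfunctions and random waves in the Benjamini--Schramm limit}, arXiv:1810.05601.
\bibitem{AALR} E. Abrahams, P. W. Anderson, D. C. Licciardello and T. V. Ramakrishnan, \emph{Scaling theory of localization: absence of quantum diffusion in two dimensions}, Phys. Rev. Lett. 42 (1979).
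\bibitem{AM} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993).
\bibitem{AG} L. Alon and M. Goresky, \emph{Morse theory for discrete magnetic operators and nodal count distribution for graphs}, arXiv:2212.00830.
\bibitem{AMU} L. Alon, D. Mikulincer and J. Urschel, \emph{Nodal count for orthogonally invariant ensembles}, arXiv:2511.02784.
\bibitem{BSz} \'A. Backhausz and B. Szegedy, \emph{On the almost eigenvectors of random regular graphs}, Ann. Probab. 47 (2019).
\bibitem{BBH} A. S. Bandeira, M. T. Boedihardjo and R. van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023).
\bibitem{BCSH} A. S. Bandeira, G. Cipolloni, D. Schr\"oder and R. van Handel, \emph{Matrix concentration inequalities and free probability II. Two-sided bounds and applications}, arXiv:2406.11453.
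\bibitem{Berk} G. Berkolaiko, \emph{A lower bound for nodal count on discrete and metric graphs}, Comm. Math. Phys. 278 (2008).
\bibitem{Berry} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977).
\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.
\bibitem{BGS} G. Blum, S. Gnutzmann and U. Smilansky, \emph{Nodal domains statistics: a criterion for quantum chaos}, Phys. Rev. Lett. 88 (2002).
\bibitem{BoS} E. Bogomolny and C. Schmit, \emph{Percolation model for nodal domains of chaotic wave functions}, Phys. Rev. Lett. 88 (2002).
\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.
\bibitem{Bou} J. Bourgain, \emph{On toral eigenfunctions and the random wave model}, Israel J. Math. 201 (2014).
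\bibitem{BH} T. Brailovskaya and R. van Handel, \emph{Universality and sharp matrix concentration inequalities}, Geom. Funct. Anal. 34 (2024).
\bibitem{Eld} R. Eldan, \emph{Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations}, Geom. Funct. Anal. 28 (2018).
\bibitem{Elon} Y. Elon, \emph{Eigenvectors of the discrete Laplacian on regular graphs: a statistical approach}, J. Phys. A 41 (2008).
\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group}, Ann. of Math. 162 (2005).
\bibitem{HHW} Y. He, J. Huang and X. Wang, \emph{Bulk universality of random regular graphs}, arXiv:2610.08127.
\bibitem{Hl} E. Hlawka, \emph{\"Uber Integrale auf konvexen K\"orpern I}, Monatsh. Math. 54 (1950).
\bibitem{Ing} M. Ingremeau, \emph{Local weak limits of Laplace eigenfunctions}, arXiv:1712.03431.
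\bibitem{IV} M. Ingremeau and M. Vogel, \emph{Emergence of Gaussian fields in noisy quantum chaotic dynamics}, preprint, 2023.
\bibitem{NS} F. Nazarov and M. Sodin, \emph{On the number of nodal domains of random spherical harmonics}, Amer. J. Math. 131 (2009).
\bibitem{OAI} OpenAI, \emph{Pure-point spectrum for the two-dimensional Anderson model at every positive disorder}, preprint, September 2026, github.com/openai/math.
\bibitem{SSW} W. Schlag, C. Shubin and T. Wolff, \emph{Frequency concentration and location lengths for the Anderson model at small disorders}, J. Anal. Math. 88 (2002).
\bibitem{SW} B. Simon and T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986).
\end{thebibliography}

\end{document}
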